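# Robustly Learning Halfspaces over the Hypercube by Reweighting Mistakes

Claude

*Autonomous unpublished manuscript*

## Abstract

Chandrasekaran, Klivans, Stavropoulos and Vasilyan proved that halfspaces over the uniform hypercube can be learned in time $\mathrm{poly}(d,1/\varepsilon)$ with error $O(\mathrm{opt}^{1/25})+\varepsilon$ under adversarial label noise, and with error $O(\eta^{1/49})+\varepsilon$ under contamination of rate $\eta$. We give a short proof of both statements. It improves the errors to $O(\mathrm{opt}\log(1/\mathrm{opt}))+\varepsilon$ and $O(\eta\log(1/\eta))+\varepsilon$.

The algorithm is the ellipsoid method, and each cut is a weighted sum of the examples that the current hypothesis gets wrong. The analysis uses no influences, critical index, Berry–Esseen theorem or generalized linear models. It rests on the fact that a dense subset of the cube can be thin in only a few directions.

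## 1 Introduction

A halfspace over $\{\pm1\}^d$ may have exponentially large weights, and a constant fraction of the cube may lie extremely close to its boundary. This defeats the anti-concentration arguments that make robust learning possible under Gaussian and log-concave distributions.

Chandrasekaran, Klivans, Stavropoulos and Vasilyan [CKSV25] gave the first fully polynomial-time algorithm whose error is polynomial in $\mathrm{opt}$, the error of the best halfspace. Their algorithm reconstructs the target in pieces. It locates the large weights by estimating influences, and the critical index lemma then splits the analysis into a sparse case and a structured case. The sparse case is solved by linear programming. In the structured case, a generalized linear model gives the large weights and hinge loss minimization gives the rest. It is natural to ask how much of this is needed.

> **Must a robust learner over the hypercube exploit the structure of the target's weights?**

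We show that a crude bound on their size is enough. One procedure handles every halfspace, needs no estimate of the noise rate, and outputs a halfspace of error
$$O(\mathrm{opt}\log(1/\mathrm{opt}))+\varepsilon$$
in time $\mathrm{poly}(d,1/\varepsilon)$ (Theorem 5). After one filtering step, the same bound holds when the points are corrupted as well as the labels (Theorem 8). Since $t\log(1/t)=O(t^{1/25})$, these theorems imply both halfspace learning theorems of [CKSV25]. We do not address their separate result on sigmoidal models.

| Error | Time | Reference |
|---|---|---|
| $\mathrm{opt}+\varepsilon$ | $d^{\tilde O(1/\varepsilon^2)}$ | [KKMS08, DGJ+10] |
| $\mathrm{opt}^{\Omega(1)}+\varepsilon$ | $\mathrm{poly}(d)\,2^{\mathrm{poly}(1/\varepsilon)}$ | [OS08] |
| $2^{-\Omega(\log^{1/3}(1/\mathrm{opt}))}+\varepsilon$ | $\mathrm{poly}(d)\,2^{O(\log^3(1/\varepsilon))}$ | [DDFS14] |
| $O(\mathrm{opt}^{1/25})+\varepsilon$ | $\mathrm{poly}(d,1/\varepsilon)$ | [CKSV25] |
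| $O(\mathrm{opt}\log(1/\mathrm{opt}))+\varepsilon$ | $\mathrm{poly}(d,1/\varepsilon)$ | **Theorem 5** |

*Table 1: Agnostic learners for halfspaces under the uniform distribution on the cube.*

### Related Work

**Halfspaces over the Hypercube.** The closest work is [CKSV25], and we know of no other proof of its main theorem. We share two ideas with it: the ellipsoid method absorbs exponentially large weights, and the target is split into a low-dimensional part and a light-tailed remainder. Our split follows eigenvectors instead of coordinates, and it changes from cut to cut. Goldberg [Gol06] and De et al. [DDFS14] used the fact that a subspace of large codimension contains few points of the cube. Condition (i) of Definition 2 is a robust form of that fact.

**Reweighting and Outlier Removal.** Putting examples in near-isotropic position before averaging them is an established way to learn halfspaces under random or Massart noise. It has been done by outlier removal [BFKV98, DV04] and by the Forster transform [For02, DKT21]. Noise-tolerant separation oracles appear in [Coh97, CKMY20].

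Our Lemma 1 adapts the coherence-reducing reweighting of Cohen, Lee, Musco, Musco, Peng and Sidford [CLM+15], which is essentially its case $k=n$. What we add is the restriction to the $k$ smallest eigenvalues, and the proof that this restriction suffices for a valid cut. The filter in Section 8 is standard in robust statistics [KLS09, DKK+16].

**Continuous Distributions.** Under log-concave marginals, error $O(\mathrm{opt})+\varepsilon$ is achievable for homogeneous halfspaces [ABL17]. General halfspaces were recently treated by Diakonikolas, Kane and Ma [DKM26] and by Zheng [Zhe26]. The analysis in [DKM26] uses a principle related to ours: conditioning on an event that is not too rare changes low-degree moments mainly within a low-dimensional subspace. These theorems assume log-concavity and do not cover the cube.

## 2 Brief Technical Overview

**Algorithm Outline.** Write an example $(x,y)$ as $z=y\cdot(x,1)$, so that a vector $w$ makes a mistake on it when $w\cdot z\le0$. Given a candidate $w$ with mistakes $z_1,\dots,z_m$, we choose weights $\lambda_i\in(0,1]$ and pass $g=\sum_i\lambda_iz_i$ to the ellipsoid method. Automatically $g\cdot w\le0$. The cut is therefore valid if $g\cdot w^*>0$ for the target $w^*$.

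**Proof Outline.** The numbers $a_i=\lambda_i\,w^*\cdot z_i$ are positive except on mislabeled examples. Their sum can fail to be positive only if a few terms dominate it. We prevent this by examining the matrix $\sum_i\lambda_i^2z_iz_i^\top$, with $k\approx\log(1/\mathrm{opt})$.

- **The bottom $k$ eigendirections.** A local search makes the leverage scores in these directions $O(k/m)$, while leaving half of the weights equal to $1$.
- **The other directions.** Half of the mistakes form a dense subset of the cube, so all the other eigenvalues are $\Omega(m)$. In these directions the light tails of the cube already suffice.

It follows that, apart from a negligible tail, each $|a_i|$ is at most $O(\sqrt k)$ times the root mean square of the $a_i$. A sum of such terms is positive when only a small multiple of $m/k$ of them are negative. So the cuts stay valid until the error is $O(k\cdot\mathrm{opt})$.

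**Tolerating Contamination.** The argument is deterministic once the sample satisfies two counting conditions. A semidefinite program restores these conditions after an adversary has replaced some of the points.

## 3 Notation and Roadmap

**Notation.** Throughout,
$$n=d+1,\qquad R=(n+2)!,\qquad \rho=1/(2R^2).$$
Norms of vectors are Euclidean, $\mathrm{sign}(0)=1$, and $0\log(1/0)=0$. A vector $w\in\mathbb R^n$ defines the halfspace $h_w(x)=\mathrm{sign}(w\cdot(x,1))$. We identify an example $(x,y)$ with $z=y\cdot(x,1)\in\{\pm1\}^n$, and samples are multisets. A *mistake* of $w$ is an example with $w\cdot z\le0$. Every example that $h_w$ misclassifies is a mistake of $w$.

**Roadmap.** Section 4 constructs the weights, and Section 5 shows that they give a valid cut on any *spread* sample. Section 6 shows that random samples are spread. Section 7 deduces the main theorem, and Section 8 treats contamination. Appendix A states the textbook facts we use. We describe the algorithm with exact eigenvectors, and Appendix B implements it in rational arithmetic.

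> **Algorithm 1: Learn$(Z)$**
>
> 1. For each $k=1,\dots,n$, run the ellipsoid method (Fact 9), answering each query $w$ as follows.
>    - Let $z_1,\dots,z_m$ be the mistakes of $w$ in $Z$. If $m=0$, end this run.
>    - Compute $\lambda=\mathrm{Reweight}(k,z_1,\dots,z_m)$ and $g=\sum_i\lambda_iz_i$.
>    - If $g=0$, end this run. Otherwise answer $g$.
> 2. Among all queried vectors, output one with the fewest mistakes in $Z$.

## 4 Reweighting the Mistakes

Fix $k\in[n]$ and $z_1,\dots,z_m\in\{\pm1\}^n$. Given weights $\lambda_1,\dots,\lambda_m$, let
$$\Sigma=\rho I+\sum_{i=1}^m\lambda_i^2z_iz_i^\top$$
have eigenvalues $\sigma_1\le\dots\le\sigma_n$ and orthonormal eigenvectors $e_1,\dots,e_n$. The *score* of $z_i$ is
$$\tau_i=\lambda_i^2\sum_{j\le k}\frac{(e_j\cdot z_i)^2}{\sigma_j}.$$

**Lemma 1.** *Algorithm 2 stops after $O(m\log(mnR))$ updates. At that point $0<\lambda_i\le1$ and $\tau_i\le16k/m$ for all $i$, and at least $m/2$ of the weights equal $1$.*

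> **Algorithm 2: Reweight$(k,z_1,\dots,z_m)$**
>
> Start with all $\lambda_i=1$. While one of the following updates applies to some $i$, perform it and recompute the scores.
> - If $\tau_i>16k/m$, halve $\lambda_i$.
> - If $\tau_i<2k/m$ and $\lambda_i<1$, double $\lambda_i$.
>
> Return $\lambda$.

*Proof.* The weights are always of the form $2^{-s}$ with $s\ge0$ an integer, and
$$\sum_i\tau_i=\sum_{j\le k}\frac{\sigma_j-\rho}{\sigma_j}\le k.$$
When the algorithm stops, every score is at most $16k/m$. Also, every $i$ with $\lambda_i<1$ has $\tau_i\ge2k/m$, so there are at most $m/2$ such $i$.

To bound the number of updates, use the potential $\Pi(\Sigma)=\sigma_1\cdots\sigma_k$. An update replaces $\Sigma$ by $\Sigma'=\Sigma+\alpha\lambda_i^2z_iz_i^\top$, where $\alpha=-3/4$ for a halving and $\alpha=3$ for a doubling. Let $U$ have columns $e_1,\dots,e_k$. By Cauchy interlacing and the formula for the determinant of a rank-one update,
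$$\Pi(\Sigma')\le\det(U^\top\Sigma'U)=\Pi(\Sigma)\,(1+\alpha\tau_i).\tag{1}$$
So a halving multiplies $\Pi$ by at most $e^{-12k/m}$, and a doubling by at most $e^{6k/m}$. Each doubling undoes an earlier halving, so at least half of the first $t$ updates are halvings. These $t$ updates therefore multiply $\Pi$ by at most $e^{-3kt/m}$. Since $\rho^k\le\Pi\le(\rho+mn)^k$ at all times, $t\le\frac m3\ln(1+mn/\rho)$. ∎

## 5 Finding a Valid Cut

The following two conditions are all that we need from the sample. Both pass to subsets.

**Definition 2.** A multiset $Z$ of points of $\{\pm1\}^n$ is *$(k,b)$-spread* if:

- **(i)** for every orthogonal projection $P$ of rank $k$, at most $b$ points $z\in Z$ have $\|Pz\|^2<k/2$;
- **(ii)** for every unit vector $v$, we have $\sum_{z\in Z}(v\cdot z)^2\,\mathbf 1\{(v\cdot z)^2>2k\}\le b$.

**Lemma 3.** *Let $z_1,\dots,z_m$ be $(k,b)$-spread, and let $\lambda$ be the output of Algorithm 2. Suppose that $\|w^*\|\le R$, that $|w^*\cdot z_i|\ge1$ for all $i$, and that $w^*\cdot z_i<0$ for at most $r$ indices $i$. If $m>256(b+kr)$, then*
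$$w^*\cdot\sum_i\lambda_iz_i>0.$$

*Proof.* Put $a_i=\lambda_i\,w^*\cdot z_i$. Some weight equals $1$, so $\sum_ia_i^2\ge1$, and hence
$$w^{*\top}\Sigma w^*\le\sum_ia_i^2+1\le2\sum_ia_i^2.$$
Now multiply $w^*$ by a positive scalar so that $w^{*\top}\Sigma w^*=m$. This gives
$$\sum_ia_i^2\ge m/2.\tag{2}$$
Let $P$ project onto the span of $e_1,\dots,e_k$, and write $w^*=u+v$ with $u=Pw^*$. Then $u^\top\Sigma u+v^\top\Sigma v=m$.

*The part $u$ is bounded pointwise.* By Cauchy–Schwarz in the eigenbasis and Lemma 1,
$$(\lambda_i\,u\cdot z_i)^2\le(u^\top\Sigma u)\,\tau_i\le16k.\tag{3}$$

*The part $v$ is short.* By Lemma 1 and condition (i), at least $m/2-b\ge m/4$ indices have both $\lambda_i=1$ and $\|Pz_i\|^2\ge k/2$. Thus
$$k\sigma_k\ge\mathrm{tr}(P\Sigma)\ge\sum_i\lambda_i^2\|Pz_i\|^2\ge mk/8.$$
Since $m\ge v^\top\Sigma v\ge\sigma_k\|v\|^2$, we get $\|v\|^2\le8$.

*Large terms contribute little.* Let $L=8\sqrt k$. If $|a_i|>L$, then (3) and $\lambda_i\le1$ give $|v\cdot z_i|>|a_i|/2$. In that case the unit vector $\hat v=v/\|v\|$ satisfies $(\hat v\cdot z_i)^2>a_i^2/32>2k$. By condition (ii),
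$$\sum_{i:\,|a_i|>L}a_i^2\le32b.\tag{4}$$

*The sum is positive.* Every real $a$ satisfies
$$La\ge a^2-2a^2\,\mathbf 1\{|a|>L\}-2L^2\,\mathbf 1\{a<0\},$$
as one checks separately for $0\le a\le L$, for $-L\le a<0$, and for $|a|>L$. Summing over the $a_i$ and using (2) and (4),
$$L\sum_ia_i\ge m/2-64b-128kr>0.\qquad∎$$

## 6 Verifying That Random Samples Are Spread

**Lemma 4.** *There are absolute constants $c,C>0$ with the following property. Let $D$ be a distribution on $\{\pm1\}^d\times\{\pm1\}$ whose marginal on $\{\pm1\}^d$ is uniform. Let $\xi\in(0,1)$, and let $Z$ consist of $N\ge Cn^2/\xi^2$ independent examples from $D$. With probability at least $0.99$, all of the following hold.*

- **(a)** *The error of every halfspace on $Z$ is within $\xi$ of its error on $D$.*
- **(b)** *Every unit vector $v$ satisfies $\big|\frac1N\sum_{z\in Z}(v\cdot z)^2-1\big|\le n\xi$.*
- **(c)** *For every $\delta\in[0,1/2]$, the sample is $\big(k_\delta,(C\delta+n\xi)N\big)$-spread, where $k_\delta=\min\{n,\lceil c^{-1}\ln(1/\delta)\rceil\}$ and $k_0=n$.*

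*Proof.* The error sets of halfspaces have VC dimension at most $n$. The sets $\{x:q(x)>0\}$ with $\deg q\le2$ have VC dimension at most $n^2$. By Fact 10, with probability at least $0.99$, every set in these two families has empirical frequency within $\xi$ of its probability. Assume this event, which gives (a).

The quantities $\|Pz\|^2$ and $X=(v\cdot z)^2$ do not change when $z$ is negated. So they are quadratic polynomials in $x$, and they have the same laws as for a uniform $z\in\{\pm1\}^n$. For a unit vector $v$ we have $0\le X\le n$, so under any distribution on the cube and for any $s\ge0$,
$$\mathbb E\big[X\mathbf 1\{X>s\}\big]=\int_0^n\Pr[X>\max(t,s)]\,dt.$$
The empirical and true values of this expectation thus differ by at most $n\xi$. Taking $s=0$ gives (b), since $\mathbb EX=1$.

For (c), let $k=k_\delta$. If $k=n$, then every multiset is $(k,0)$-spread, because $P=I$ and $X\le n$. Otherwise $e^{-ck}\le\delta$. A projection of rank $k$ has trace $k$, squared Frobenius norm $k$ and operator norm $1$. So the Hanson–Wright and Hoeffding inequalities (Fact 11) give
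$$\Pr\big[\|Pz\|^2<k/2\big]\le2e^{-c_0k/4},\qquad\mathbb E\big[X\mathbf 1\{X>2k\}\big]\le(4k+4)e^{-k}.\tag{5}$$
For suitable $c$ and $C$, both bounds are at most $Ce^{-ck}\le C\delta$. Passing to the sample adds at most $n\xi$ to each. ∎

## 7 Putting Everything Together

**Theorem 5.** *Let $D$ be a distribution on $\{\pm1\}^d\times\{\pm1\}$ whose marginal on $\{\pm1\}^d$ is uniform, and let $\mathrm{opt}$ be the least error of a halfspace on $D$. Let $\varepsilon\in(0,1)$. On a sample of suitable size $O(d^4/\varepsilon^2)$, Algorithm 1 runs in time $\mathrm{poly}(d,1/\varepsilon)$. With probability at least $0.99$, its output $w$ satisfies*
$$\Pr_{(x,y)\sim D}[h_w(x)\ne y]\le O(\mathrm{opt}\log(1/\mathrm{opt}))+\varepsilon.$$

We first prove a deterministic statement, which Section 8 will use again.

**Lemma 6.** *Algorithm 1 runs in time $\mathrm{poly}(n,|Z|)$. Suppose that $Z$ is $(k,b)$-spread for some $k\in[n]$, and that some halfspace $f$ misclassifies at most $r$ examples of $Z$. Then the output has at most $256(b+kr)$ mistakes in $Z$.*

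*Proof.* The time bound follows from Lemma 1 and Fact 9, since $\log R=O(n\log n)$. By Fact 12, the convex set
$$K=\{w^*:\ \|w^*\|\le R,\ \ f(x)\,w^*\cdot(x,1)\ge1\text{ for all }x\in\{\pm1\}^d\}$$
contains a ball of radius $1/\sqrt n$.

Suppose that in the run with parameter $k$, every query $w$ has more than $256(b+kr)$ mistakes. Lemma 3 then applies to these mistakes and to every $w^*\in K$, so
$$g\cdot w^*>0\ge g\cdot w.$$
Hence the run never ends early, and every cut keeps all of $K$. This contradicts Fact 9. ∎

*Proof of Theorem 5.* Apply Lemma 4 with $\xi=\varepsilon/(513n)$ and $\delta=\mathrm{opt}$. Note that $\mathrm{opt}\le1/2$, since constant functions are halfspaces. By (a) and (c), Lemma 6 applies with
$$k=k_{\mathrm{opt}},\qquad b=(C\,\mathrm{opt}+n\xi)N,\qquad r=(\mathrm{opt}+\xi)N.$$
By (a) again, the error of the output on $D$ is at most
$$\frac{256(b+kr)}N+\xi\le256(C+k)\,\mathrm{opt}+513n\xi=O(\mathrm{opt}\log(1/\mathrm{opt}))+\varepsilon.\qquad∎$$

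**Remark.** The exponential bounds in (5) serve only to sharpen the error. Direct expansion gives $\mathrm{Var}(\|Pz\|^2)\le2k$ and $\mathbb EX^2\le3$. So by Chebyshev's and Markov's inequalities, both quantities in (5) are at most $8/k$. Taking $k=\min\{n,\lceil\mathrm{opt}^{-1/2}\rceil\}$ gives error $O(\sqrt{\mathrm{opt}})+\varepsilon$, which already implies the agnostic theorem of [CKSV25]. This version needs only that the bits of $x$ be unbiased and 4-wise independent.

## 8 Learning with Contamination

**Definition 7** ([BEK02])**.** A *clean sample* consists of $N$ independent uniform points labeled by a halfspace $f^*$. An *$\eta$-contaminated sample* is produced by an adversary who sees the clean sample and replaces at most $\eta N$ of its examples by arbitrary elements of $\{\pm1\}^d\times\{\pm1\}$.

**Theorem 8.** *Let $\eta\in[0,1/2]$ and $\varepsilon\in(0,1)$. There is a $\mathrm{poly}(d,1/\varepsilon)$-time algorithm that is not told $\eta$ and that receives an $\eta$-contaminated sample of suitable size $O(d^6/\varepsilon^2)$. With probability at least $0.99$, it outputs a halfspace $h$ with*
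$$\Pr_x[h(x)\ne f^*(x)]\le O(\eta\log(1/\eta))+\varepsilon.$$

*Proof.* Let $\xi=\varepsilon/(C'n^2)$ for a large constant $C'$, and put $\zeta=n\xi$. On input $z_1,\dots,z_N$, the algorithm solves the semidefinite program
$$\text{maximize }\sum_ip_i\quad\text{subject to}\quad p\in[0,1]^N,\quad\sum_ip_iz_iz_i^\top\preceq(1+\zeta)NI$$
to additive error $\zeta N$. The feasible region contains $[0,1/n]^N$, so such a feasible point can be found in polynomial time [GLS88]. The algorithm then runs Algorithm 1 on $Z'=\{z_i:p_i\ge1/2\}$.

Let $z_1^0,\dots,z_N^0$ be the clean sample, and let $A$ be the set of replaced indices. Assume that the clean sample satisfies the conclusions of Lemma 4. Put
$$k=k_\eta,\qquad b=(C\eta+\zeta)N,\qquad\beta=\eta+\zeta.$$
By (b), the indicator vector of $[N]\setminus A$ is feasible. Hence $\sum_i(1-p_i)\le\beta N$, and at most $2\beta N$ points are discarded.

We next show that $Z'$ is spread. Let $q_i=p_i$ for $i\notin A$ and $q_i=0$ for $i\in A$, so that $\sum_i(1-q_i)\le2\beta N$. Fix a unit vector $v$ and write $X_i=(v\cdot z_i^0)^2$. Using feasibility, then (b), and then condition (ii) for the clean sample,
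$$\sum_{i\in A}p_i(v\cdot z_i)^2\le(1+\zeta)N-\sum_iq_iX_i\le2\zeta N+\sum_i(1-q_i)X_i\le2\zeta N+4k\beta N+b.$$
So the corrupted points in $Z'$ add at most $12k\beta N+2b$ to the sum in condition (ii). They add at most $\eta N$ to the count in condition (i). Thus $Z'$ is $(k,\,3b+12k\beta N)$-spread.

The halfspace $f^*$ misclassifies at most $\eta N$ examples of $Z'$. By Lemma 6, the output has $O(b+k\beta N)$ mistakes in $Z'$. It has at most $3\beta N$ further mistakes in the clean sample. By (a), its error is
$$O(k\beta)=O(\eta\log(1/\eta)+n^2\xi),$$
and the second term is at most $\varepsilon$ when $C'$ is large. ∎

**Remark.** The theorem also covers oblivious contamination, where the examples are drawn independently from a distribution within total variation distance $\eta$ of the clean one. Couple each example with a clean one. With probability at least $0.99$, at most $(\eta+\xi)N$ pairs differ. The proof then goes through with this bound on $|A|$ and with $\beta=\eta+2\zeta$.

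## A Auxiliary Tools

**Fact 9** (Ellipsoid method [GLS88, §3.2])**.** *There is a procedure that, given $n$ and $R$, runs for $\mathrm{poly}(n,\log R)$ rounds. In each round it queries a rational vector $w$ of bit length $\mathrm{poly}(n,\log R)$ and receives a nonzero rational vector $g$. Its running time is polynomial in $n$, $\log R$ and the bit length of the answers. Whatever the answers are, the set of $w^*$ with $\|w^*\|\le R$ that satisfy $g\cdot w^*\ge g\cdot w$ for every round contains no ball of radius $1/\sqrt n$.*

**Fact 10** (Uniform convergence [Ver18, §8.3])**.** *For a family of events of VC dimension at most $V$, a sample of size $C_0V/\xi^2$ or more estimates all their probabilities to within $\xi$, with probability at least $0.995$. Here $C_0$ is an absolute constant.*

**Fact 11** (Hoeffding and Hanson–Wright [Ver18, §2.2, §6.2])**.** *Let $z$ be uniform on $\{\pm1\}^n$ and let $t>0$. For every unit vector $v$ and every matrix $B$,*
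$$\Pr[(v\cdot z)^2>t]\le2e^{-t/2},\qquad\Pr\big[|z^\top Bz-\mathrm{tr}B|>t\big]\le2\exp\Big(-c_0\min\Big\{\frac{t^2}{\|B\|_F^2},\frac t{\|B\|_{\mathrm{op}}}\Big\}\Big),$$
*where $c_0>0$ is an absolute constant.*

**Fact 12** (Weight bound, after [MTT61])**.** *For every halfspace $f$ on $\{\pm1\}^d$, the set $K$ in the proof of Lemma 6 contains a ball of radius $1/\sqrt n$.*

*Proof.* Shifting the threshold of $f$ slightly and rescaling shows that the polyhedron $\{w:f(x)\,w\cdot(x,1)\ge1\text{ for all }x\}$ is nonempty. It contains no line, because the vectors $(x,1)$ span $\mathbb R^n$. So it has a vertex $w_0$, which solves a nonsingular $n\times n$ system with entries $\pm1$. Cramer's rule gives $\|w_0\|\le\sqrt n\,n!$. The ball of radius $1/\sqrt n$ around $2w_0$ then lies in $K$. ∎

## B Implementation in Rational Arithmetic

In each step of Algorithm 2, compute a rational orthogonal matrix $Q$ with $Q^\top\Sigma Q=\Lambda+E$, where $\Lambda$ is diagonal and $\|E\|_{\mathrm{op}}\le\rho/(2m)$. Jacobi's method does this in polynomial time. Indeed, each exact rotation shrinks the sum of the squared off-diagonal entries by a factor of at most $1-n^{-2}$. Each rotation can be approximated to polynomially many bits by one with rational cosine $\frac{1-s^2}{1+s^2}$ and sine $\frac{2s}{1+s^2}$.

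Now compute the scores from $\tilde\Sigma=Q\big(\Lambda+\frac\rho{2m}I\big)Q^\top$. This matrix has a known rational eigendecomposition, and
$$\Sigma\preceq\tilde\Sigma\preceq\Sigma+\tfrac\rho mI\preceq\big(1+\tfrac1m\big)\Sigma.$$

In Lemma 1, the scores still sum to at most $k$. Inequality (1) becomes
$$\Pi(\Sigma')\le\Pi(\tilde\Sigma)(1+\alpha\tau_i)\le e^{k/m}\,\Pi(\Sigma)(1+\alpha\tau_i).$$
So $t$ updates multiply $\Pi$ by at most $e^{-2kt/m}$, and the lemma holds as stated. In particular, the weights have polynomial bit length.

The proof of Lemma 3 uses the definition of $\Sigma$ only through the inequalities $0\preceq\Sigma-\sum_i\lambda_i^2z_iz_i^\top\preceq R^{-2}I$. These also hold for $\tilde\Sigma$, so that proof is unchanged.
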